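# Stein canonical extensions and a Beauville–Bogomolov decomposition for foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Höring and Peternell that a non-uniruled compact Kähler manifold with a Stein canonical extension is an étale quotient of a torus. The argument adapts Maculan's description of the universal vector extension on the universal cover. It requires a structure theorem, which we also prove: after a finite étale cover, every regular foliation with vanishing first Chern class on a compact Kähler manifold is the product of a simply connected Calabi–Yau manifold and a Hermitian flat foliation. This settles a conjecture of Pereira and Touzet, and two conjectures of Druel, Pereira, Pym and Touzet on Poisson manifolds.

## 1. Introduction

Let $(X,\omega)$ be a connected compact Kähler manifold of dimension $n$. The class $[\omega]\in H^1(X,\Omega_X)$ defines an extension $0\to\mathcal O_X\to\mathcal V\to T_X\to0$. The *canonical extension* of $X$ is the affine bundle
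$$Z_\omega=\mathbb P(\mathcal V)\smallsetminus\mathbb P(T_X).$$
For an abelian variety it is the universal vector extension.

Greb and Wong [GW] proved that $Z_\omega$ is Stein for tori, and asked whether it is Stein exactly when $T_X$ is nef. Höring and Peternell conjectured the following statement [HP2, Conjecture 1.11].

**Theorem A.** *If $X$ is not uniruled and $Z_\omega$ is Stein, then $X$ is a finite étale quotient of a torus.*

This was known for projective $X$ with $n\le3$ [HP2, Theorem 1.12]. The Greb–Wong question was recently settled for projective surfaces [HP2, Mü, DH]. Theorem A answers it for all non-uniruled compact Kähler manifolds. We do not settle the uniruled case.

One obstacle in higher dimension was a conjecture of Pereira and Touzet [PT, 6.5]. It predicts that a regular foliation on a projective manifold has algebraic leaves if it has $c_1=0$, has $c_2\ne0$, and is stable on every finite étale cover. The next theorem contains this conjecture. Here $X$ may be uniruled or non-projective.

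**Theorem B.** *Let $F\subset T_X$ be a regular foliation with $c_1(F)=0$ in $H^2(X,\mathbb R)$.*

1. *$F$ is a direct summand of $T_X$.*
2. *There is a finite étale cover $Y\times X'\to X$ on which $F$ becomes $T_Y\boxplus U$. Here $Y$ is simply connected with trivial canonical bundle, and $U$ is a regular foliation on $X'$ that is Hermitian flat as a vector bundle.*
3. *For every holomorphic complement $G$ of $F$, the universal cover is a product $(Y\times\mathbb C^k)\times N$ whose two factors are tangent to $F$ and $G$.*

In particular, a rationally connected manifold has no such foliation of positive rank.

Earlier results cover:

- codimension one [To];
- foliations with a compact leaf on projective manifolds [LPT];
- certain cases of small rank or codimension on projective manifolds [Dr];
- algebraicity of leaves in the projective case when all symmetric powers of $F$ are stable and $c_2\neq0$ [HP1];
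- numerically flat foliations [PT, DPPT2], and rank two on projective manifolds [DPPT2].

For uniruled $X$, even part (1) was open.

**Corollary C.** *Let $\pi$ be a holomorphic Poisson structure on $X$, and let $2k$ be the minimal dimension of a symplectic leaf. Then $h^{2j,0}(X)\ne0$ for $0\le j\le k$. The universal cover of $(X,\pi)$ is the product of a symplectic manifold of dimension $2k$ and a Poisson manifold.*

Thus $\pi$ has a zero whenever $h^{2,0}(X)=0$, for example on every Fano manifold. The two assertions are the conjectures of [DPPT2, §1.4]. There the first was proved for projective $X$ with $n\le6$ and some Fano manifolds with $n\le8$, and the second for projective $X$ with $n\le5$.

**Method.** Maculan [Ma] constructs the universal vector extension of an abeloid variety from an Atiyah extension and pulls it back to the universal cover. There it projects to a vector space, on which the deck group acts through its universal vector hull.

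In §6 we construct such a projection for $Z_\omega$ along any Hermitian flat foliation. Its level sets isolate the remaining cotangent directions, where a maximum principle obstructs the Stein property.

Theorem B reduces Theorem A to that situation. Its proof has two new ingredients. A Monge–Ampère equation on the leaves produces an invariant measure (§3). The symmetry of the Atiyah class of $T_X$ then restricts the holonomy of $F$ (§5).

## 2. Conventions and quoted results

A *regular foliation* is an involutive holomorphic subbundle of $T_X$. A bundle $E$ is *pseudoeffective* if $\mathcal O(1)$ is pseudoeffective on the bundle $\mathbb P(E)$ of hyperplanes. Degrees and slopes refer to $\omega$ unless stated otherwise.

We use the Uhlenbeck–Yau theorem, the Beauville–Bogomolov decomposition, and these standard facts.

- Line bundles with $c_1=0$ are Hermitian flat.
- With Hermitian flat coefficients, holomorphic forms are closed, and harmonic $(0,s)$-forms are conjugates of holomorphic forms.
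- Suppose the curvature $\Theta$ of a Hermitian holomorphic bundle satisfies $\Lambda_\omega\Theta=0$. Then holomorphic endomorphisms are parallel, and $\int\operatorname{tr}(\Theta\wedge\Theta)\wedge\omega^{n-2}$ is a nonzero multiple of $\|\Theta\|^2$.

We also quote the following results. The Kähler versions in (R1) are taken from the preprints [Ou, CP].

**(R1)** [Ou; CP, Theorem 1.3 and Corollary 1.5].

- (a) If $X$ is not uniruled, then $K_X$ is pseudoeffective.
- (b) A possibly singular foliation with $\mu_{\min}>0$ is induced by a meromorphic map, and the closures of its general leaves are rationally connected.
- (c) A regular foliation $E$ with $E^*$ not pseudoeffective is induced by a meromorphic map.

**(R2)** [LPT, §5; DPPT2, §3.2]. If $K_X$ is pseudoeffective, a saturated subsheaf of $T_X$ with $c_1=0$ is a regular foliation.

**(R3)** [DPPT1, §3.3]. Let $T_X=E\oplus E'$ with both summands involutive, and let $E$ have a compact leaf $L$ with finite holonomy.

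- After a finite étale cover, the pair is a suspension: $E$ is tangent to a smooth fibration on which $E'$ is a flat connection.
- If moreover $\pi_1(L)$ is finite and $\widetilde L$ has no nonzero vector fields, a finite étale cover is $\widetilde L\times X'$, with $E=T_{\widetilde L}$ and $E'=T_{X'}$.

**(R4)** [CY, Theorem 4.4]. Let $(L,\omega)$ be a complete Kähler $r$-fold of bounded geometry. Let $f$ be bounded with all its derivatives, and let $\varepsilon>0$. Then there is $\varphi$, bounded with all its derivatives, such that $g=\omega+i\partial\bar\partial\varphi$ is uniformly equivalent to $\omega$ and $g^r=e^{\varepsilon\varphi+f}\omega^r$.

**(R5)** (Cartan, Kobayashi–Nagano [KN]; the list is reproduced in [MS].) Let $\mathfrak s\subset\mathfrak{sl}(V)$ be a complex Lie algebra acting irreducibly. If its prolongation
$$\mathfrak s^{(1)}=\ker(V^*\otimes\mathfrak s\to\wedge^2V^*\otimes V)$$
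is nonzero, then $\mathfrak s$ is $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$.

**(R6)** [LZZ]. A holomorphic bundle with $\mu_{\min}>0$ has a Hermitian metric with $i\Lambda_\omega\Theta$ positive definite.

**(R7)** [HP2, Corollary 1.7]. If $Z_\omega$ is Stein, then $T_X$ is pseudoeffective.

## 3. An invariant measure

**Proposition 3.1.** *Let $(L,\omega)$ be a connected complete Kähler $r$-fold of bounded geometry. Suppose $\operatorname{Ric}\omega=i\partial\bar\partial f$, with $f$ bounded together with all its derivatives. Then for each $\varepsilon>0$ there is a positive Lipschitz function $\chi\in L^2$ with*
$$\int_L|d\chi|^2\,\omega^r\le C\varepsilon\int_L\chi^2\,\omega^r ,$$
*where $C$ depends only on $r$ and $\sup|f|$.*

*Proof.* Take $\varphi$ and $g$ from (R4), and put $u=\varepsilon\varphi$. The Omori–Yau maximum principle gives $u\le\sup|f|$. Moreover,
$$\operatorname{Ric}g=-\varepsilon(g-\omega)\ge-\varepsilon g.$$
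By Bishop's inequality, the $g$-balls of radius $R$ about a point $o$ have volume $O(e^{a\sqrt\varepsilon R})$, where $a>0$ depends only on $r$. Put
$$\chi=\exp\bigl(-a\sqrt\varepsilon\,\operatorname{dist}_g(o,\cdot)\bigr).$$
Then $\chi^2$ is integrable, and almost everywhere
$$i\partial\chi\wedge\bar\partial\chi\le a^2\varepsilon\chi^2g. \tag{3.1}$$

For $0\le j\le r$ set
$$I_j=\int_L\chi^2e^{-u}\,\omega^j\wedge g^{r-j}.$$
Fix $j<r$ and let $S=\omega^j\wedge g^{r-j-1}$, a closed positive form. We may integrate by parts, because the metrics are complete, $u$ is bounded in $C^2$, and $\chi^2$ and its gradient are integrable. This gives
$$
\begin{aligned}
\varepsilon(I_{j+1}-I_j)&=-\int\chi^2e^{-u}\,i\partial\bar\partial u\wedge S\\
&=\int e^{-u}\Bigl(2\chi\operatorname{Re}(i\partial\chi\wedge\bar\partial u)-\chi^2\,i\partial u\wedge\bar\partial u\Bigr)\wedge S\\
&\le\int e^{-u}\,i\partial\chi\wedge\bar\partial\chi\wedge S\ \le\ a^2\varepsilon I_j .
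\end{aligned}
$$
Hence $I_{r-1}\le(1+a^2)^{r-1}I_0$. Since $I_0=\int\chi^2e^f\omega^r$, another use of (3.1) yields
$$\int e^{-u}\,i\partial\chi\wedge\bar\partial\chi\wedge\omega^{r-1}\le a^2\varepsilon(1+a^2)^{r-1}\int\chi^2e^f\omega^r.$$
The upper bounds on $u$ and $f$ finish the proof. ∎

Let $F$ be a regular foliation of rank $r>0$ on $X$ with $c_1(F)=0$. Give $\det F$ a flat Hermitian metric. The tautological section $\Omega$ of $\wedge^rF^*\otimes\det F$ is a leafwise holomorphic volume form with flat coefficients.

**Corollary 3.2.** *There is a probability measure $m$ on $X$ such that*
$$\int_X\frac{d_F\beta}{\omega^r|_F}\,dm=0 \tag{3.2}$$
*for every smooth leafwise $(2r-1)$-form $\beta$ on $X$. Its support is a union of leaves.*

*Proof.* We use the usual averaging construction of foliation cycles [Su]. Write $i^{r^2}\Omega\wedge\bar\Omega=e^f\omega^r|_F$ with $f\in C^\infty(X)$. A finite foliated atlas shows that any leaf $L$ satisfies the hypotheses of Proposition 3.1.

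Normalize $\chi^2\omega^r$ to have mass one and push it to $X$, obtaining $m_\varepsilon$. By Stokes and Cauchy–Schwarz, the integral in (3.2) against $m_\varepsilon$ is $O(\sqrt\varepsilon)$. Let $m$ be a weak limit as $\varepsilon\to0$.

In a foliated chart write $\omega^r|_F=h\,dx$, with $x$ real coordinates on the plaques. By (3.2), each $\partial/\partial x_i$ annihilates the measure $m/h$. So the support of $m$ is locally a union of plaques. ∎

## 4. Splitting and polystability

**Lemma 4.1.** *The kernel of a surjection of vector bundles $T_X\to Q$ with $c_1(Q)=0$ is involutive.*

*Proof.* The top exterior power of the surjection is a holomorphic form with values in the flat line bundle $\det Q$. It is closed and has the same kernel. ∎

**Lemma 4.2.** *Let $F$ be a regular foliation with $c_1(F)=0$, or let $F=T_X$ with $X$ not uniruled. Then every subsheaf $S\subset F$ has degree $\le0$ for every Kähler class. If $\deg_\omega S=0$, then $c_1(S)=0$.*

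*Proof.* Suppose the maximal destabilizing subsheaf $F_1\subset F$ has positive slope. The bracket map $\wedge^2F_1\to F/F_1$ vanishes for slope reasons, so $F_1$ is a foliation. By (R1b), a rational curve $c:\mathbb P^1\to X$ tangent to $F$ passes through a general point. This excludes the second case.

In the first case, choose the point very general, so that $c$ is free and $\deg c^*T_X\ge2$. The curve lies in a leaf of $F$, so the Bott connection makes $c^*(T_X/F)$ flat. Then $\deg c^*T_X=\deg c^*F=0$, a contradiction.

Finally, suppose $\deg_\omega S=0$. We may assume $n\ge2$. The function $\kappa\mapsto c_1(S)\kappa^{n-1}$ on the Kähler cone has a maximum at $[\omega]$. Differentiating gives $c_1(S)[\omega]^{n-2}=0$. Hard Lefschetz gives $c_1(S)=0$. ∎

The next argument comes from [LPT] and [DPPT2, §3.4].

**Lemma 4.3.** *Let $M$ be a Hermitian flat line bundle and $v\in H^0(\wedge^sT_X\otimes M^*)$. Suppose the $\bar\partial$-closed $(0,s)$-form $\iota_v\omega^s$ is not $\bar\partial$-exact. Then there is $\alpha\in H^0(\Omega_X^s\otimes M)$ with $\alpha(v)=1$.*

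*Proof.* The harmonic part of $\iota_v\omega^s$ is $\bar\alpha$ for a nonzero holomorphic $\alpha$. The pointwise inner product of $\iota_v\omega^s$ with $\bar\alpha$ is a universal nonzero multiple of $\alpha(v)$, and its integral is $\|\alpha\|^2$. So the holomorphic function $\alpha(v)$ is a nonzero constant. Rescale $\alpha$. ∎

**Proposition 4.4.** *Let $F$ be a regular foliation with $c_1(F)=0$. Every saturated subsheaf $S\subset F$ of degree zero is an involutive direct summand of $T_X$. In particular, $F$ is polystable.*

*Proof.* Let $s=\operatorname{rk}S>0$. By Lemma 4.2, $M=\det S$ is Hermitian flat. Let $v\in H^0(\wedge^sF\otimes M^*)$ define $S$.

It suffices to show that $\iota_v\omega^s$ is not $\bar\partial$-exact. Indeed, take $\alpha$ from Lemma 4.3. Then $v$ vanishes nowhere, so $S$ is a subbundle. The map
$$T_X\to\wedge^{s-1}S^*\otimes M\simeq S,\qquad \xi\mapsto(\iota_\xi\alpha)|_S$$
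is a projection onto $S$. Applying this to both $F$ and $S$, we can write $F=S\oplus S'$ and $T_X=F\oplus G$. Then $S=F\cap(S\oplus G)$ is involutive by Lemma 4.1.

Suppose, then, that $\iota_v\omega^s=\bar\partial\gamma$. Put $\eta=\iota_v\Omega$. In a unitary frame of $F$ one computes
$$(\iota_v\omega^s)\wedge\Omega\wedge\bar\eta=c\,|v|^2|\Omega|^2\omega^r\quad\text{on }F, \tag{4.1}$$
where $c\ne0$ is a universal constant. If $d_F\eta=0$, the left side equals $d_F(\gamma\wedge\Omega\wedge\bar\eta)$. Corollary 3.2 then forces $v=0$ on the support of $m$.

*The case $S=F$.* Here $\eta=1$ and $v$ vanishes nowhere, a contradiction. Thus $F$ is a direct summand of $T_X$.

*The general case.* By the first case, $\eta$ extends to a holomorphic form on $X$ with flat coefficients, so it is closed. Hence $v$ vanishes on some leaf.

The union of the leaves on which $v$ vanishes is a proper analytic subset, as one sees in a foliated chart. Its iterated singular loci are also unions of leaves. So $v$ vanishes on a compact submanifold $W\subsetneq X$ that is a union of leaves.

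Let $b:\widehat X\to X$ be the blow-up of $W$. Locally we blow up only the transversal factor. Hence $b^*F$ is a regular foliation with $c_1=0$ on the compact Kähler manifold $\widehat X$.

The section $b^*v$ vanishes on the divisor $b^{-1}(W)$. The saturated subsheaf of $b^*F$ induced by $S$ therefore has determinant $b^*M\otimes\mathcal O(D)$, with $D$ effective and nonzero. Its degree is positive, contradicting Lemma 4.2. ∎

This proves Theorem B(1).

## 5. Holonomy and the decomposition

**Lemma 5.1.** *Let $E$ be a direct summand of $T_X$ with $c_1(E)=0$. Suppose $E$ has a Hermitian metric with $\Lambda_\omega\Theta=0$ and $\Theta\ne0$. Suppose the closure $K$ of its holonomy group is connected and acts irreducibly on a fibre $V$. Then $K$ is transitive on the lines of $V$.*

*Proof.* The form $\operatorname{tr}\Theta$ is closed and primitive, hence harmonic. It is also exact, so it is zero. Thus $\Theta$ takes values in the parallel subbundle $\mathfrak s_E\subset\operatorname{End}E$ defined by
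$$\mathfrak s=\operatorname{Lie}(K)_{\mathbb C}\cap\mathfrak{sl}(V).$$
The centre of $K$ consists of scalars, so $\mathfrak s$ is semisimple and irreducible on $V$.

Write $T_X=E\oplus E'$ and choose a direct sum metric. If $\Gamma_{ij}^k$ are the coefficients of its Chern connection, the curvature is $\bar\partial\Gamma_{ij}^k$. The skew-symmetrization of the curvature in $i,j$ is therefore $\bar\partial$ of the globally defined torsion tensor. Taking the $E$-component, we find that $\delta\Theta$ is $\bar\partial$-exact, where
$$\delta:\Omega_X\otimes\mathfrak s_E\to\wedge^2\Omega_X\otimes E$$
is skew-symmetrization.

The map $\delta$ is the direct sum of the two maps
$$E'^*\otimes\mathfrak s_E\to E'^*\otimes E^*\otimes E,\qquad E^*\otimes\mathfrak s_E\to\wedge^2E^*\otimes E,$$
whose targets are distinct summands of $\wedge^2\Omega_X\otimes E$. The first has a holomorphic left inverse, given by the parallel projection onto $\mathfrak s_E$. The second is parallel, with fibrewise kernel $\mathfrak s^{(1)}$.

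If $\mathfrak s^{(1)}=0$, the second map has a parallel, hence holomorphic, left inverse. Then $\Theta$ itself is $\bar\partial$-exact. This gives $\int\operatorname{tr}(\Theta\wedge\Theta)\wedge\omega^{n-2}=0$, so $\Theta=0$, contrary to assumption.

By (R5), $\mathfrak s$ is therefore $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$. The corresponding compact groups are transitive on lines. ∎

The next lemma is a form of a theorem of Höring–Peternell [HP1]. The proof follows the idea of [CCP].

**Lemma 5.2.** *Let $E$ be a Hermitian holomorphic bundle with $\Lambda_\omega\Theta=0$ and $\Theta\neq0$. Suppose the closure of its holonomy group is transitive on the lines of a fibre. Then neither $E$ nor $E^*$ is pseudoeffective.*

*Proof.* The hypotheses are self-dual, so we treat $E$. Let $e$ be its rank, and let $\beta$ be the curvature form of $\mathcal O(1)$ on $\mathbb P(E)$. The Chern connection splits $\beta$ into a vertical Fubini–Study form $\beta_V$ and a horizontal form $\beta_H$, with $\beta_H\wedge\omega^{n-1}=0$. Hence
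$$\gamma:=\beta^{e-1}\wedge\omega^{n-1}=\beta_V^{e-1}\wedge\omega^{n-1}$$
is closed and semipositive, and $\beta\wedge\gamma=0$.

Suppose $\beta+i\partial\bar\partial\varphi\ge0$ for a quasi-plurisubharmonic $\varphi$. Then $\psi=e^\varphi$ is bounded and satisfies $i\partial\bar\partial\psi\ge-\psi\beta$. The measure $i\partial\bar\partial\psi\wedge\gamma$ is nonnegative with total mass zero, so it vanishes. Integration by parts for bounded quasi-plurisubharmonic functions gives
$$\int i\partial\psi\wedge\bar\partial\psi\wedge\gamma=0.$$

Thus the horizontal derivatives of $\psi$ vanish. So the flow of the horizontal lift of any smooth vector field on $X$ preserves $\psi$ almost everywhere. It preserves $\psi$ everywhere, since $\psi$ equals its essential upper limit at each point.

The set where $\psi$ is maximal is therefore closed, nonempty and invariant under parallel transport. By transitivity it is all of $\mathbb P(E)$. Hence $\varphi$ is constant and $\beta\ge0$. The trace-free form $\beta_H$ must then vanish, which means $\Theta=0$. This is a contradiction. ∎

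**Proof of Theorem B(2).** We use induction on the rank of $F$. By Proposition 4.4 and Uhlenbeck–Yau, $F$ has a metric with $\Lambda_\omega\Theta=0$. If $\Theta=0$ we are done.

Otherwise, pass to a finite étale cover on which the closure of the holonomy group is connected. Further finite étale covers do not change this closure. Let $E$ be a non-flat irreducible parallel summand of $F$, and write
$$F=E\oplus F',\qquad T_X=F\oplus G,\qquad E'=F'\oplus G.$$
By §4, $c_1(E)=0$, and $E$, $F'$ and $E'$ are involutive.

By Lemmas 5.1 and 5.2 and (R1c), $E$ is induced by a meromorphic map. Since $E$ is regular, the closure of a general leaf is locally a finite union of plaques, so the leaf is compact. Its holonomy is trivial: it preserves the meromorphic map, which is injective on a small general transversal.

By (R3), after another cover, $(E,E')$ is a suspension with compact fibre $L$, and $c_1(L)=0$. The monodromy preserves $[\omega|_L]$. It therefore preserves the unique Ricci-flat metric in this class. The flat de Rham factor of $T_L$ thus defines a Hermitian flat holomorphic direct summand $E_0$ of $E$.

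Holomorphic endomorphisms of $E$ are parallel, hence scalar, so $E_0$ is $0$ or $E$. If $E_0=E$, the Chern–Weil integral $\int\operatorname{tr}(\Theta_E\wedge\Theta_E)\wedge\omega^{n-2}$ vanishes, forcing $\Theta_E=0$. So $E_0=0$. By Beauville–Bogomolov, $\pi_1(L)$ is finite and $\widetilde L$ has no nonzero vector fields.

Now (R3) gives a cover $\widetilde L\times X_1$ with $E=T_{\widetilde L}$ and $E'=T_{X_1}$. The projector $E'\to F'$ is constant along the compact factor $\widetilde L$. So $F'$ comes from a regular foliation on $X_1$ with $c_1=0$ and smaller rank. Apply the induction hypothesis. ∎

**Lemma 5.3** (compare [PT, DPPT2]). *Let $U$ be a Hermitian flat regular foliation with fibre $V$. Let $\theta:T_X\to U$ be a holomorphic projection with kernel $G$. Then $\widetilde X=V\times N$, with $U=T_V$, $G=T_N$ and $\theta=dw$, where $w$ is the coordinate on $V$. The deck group acts diagonally, and by affine isometries on $V$.*

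*Proof.* The form $\theta$ is closed. So on $\widetilde X$ it equals $dw$ for a holomorphic map $w:\widetilde X\to V$, equivariant for an action by affine isometries.

Flat sections of $U$ on $\widetilde X$ are bounded vector fields, hence complete. The bracket of two of them lies in $U$, and it lies in $\ker\theta$ because $d\theta=0$. So they commute and define a holomorphic action of $V$ with $w(a\cdot x)=w(x)+a$.

Put $N=w^{-1}(0)$. The action identifies $V\times N$ with $\widetilde X$. Deck transformations preserve both foliations, so they act diagonally. ∎

**Proof of Theorem B(3).** On $Y\times X'$, restrict the projection onto $F$ along $G$ to the summand $T_{X'}$. Its $T_Y$-component vanishes, because $Y$ has no nonzero vector fields. Its $U$-component is constant along $Y$. Hence $G$ comes from a complement of $U$ on $X'$, and Lemma 5.3 applies. ∎

## 6. The canonical extension over the universal cover

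We identify $Z_\omega$ with the smooth bundle of $(1,0)$-covectors $p$ on $X$. Wherever $\omega=i\partial\bar\partial\phi$, the map
$$(x,p)\mapsto(x,\,p+\partial\phi(x))$$
is a biholomorphism onto the holomorphic cotangent bundle. Let $\widetilde Z$ be the pullback of $Z_\omega$ to $\widetilde X$.

**Lemma 6.1.** *Let $U$ be a Hermitian flat regular foliation. There are a complement $G$, with associated product $\widetilde X=V\times N$, an element $A\in GL(V)$, and a smooth section $f$ of $U^*$ on $X$, such that*
$$Q_v=p(v)+f(v)+\langle v,Aw\rangle$$
*is holomorphic on $\widetilde Z$ for every $v\in V$.*

Here $\langle\,,\rangle$ is the flat metric, antilinear in its second variable. The map $Q:\widetilde Z\to V^*$ is the analogue of Maculan's projection. For a torus $V/\Gamma$, the pair $(w,Q)$ gives the classical presentation $(V\times\bar V)/\Gamma$ of the universal vector extension.

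*Proof.* Define a $\bar\partial$-closed $(0,1)$-form $a$ with values in $U^*$ by $a(v)(\bar\xi)=\langle v,\xi\rangle_\omega$. By Hodge theory there are $f$ and a holomorphic map $\tau:T_X\to U$ with
$$a(v)=\bar\partial(f(v))+\langle v,\tau(\cdot)\rangle \tag{6.1}$$
for all local flat sections $v$.

Let $\sigma:T_X\to U$ be holomorphic. The pointwise inner product of $a$ with the harmonic form $v\mapsto\langle v,\sigma(\cdot)\rangle$ is the constant $\operatorname{tr}(\sigma|_U)$. Hence
$$(\sigma,\tau)_{L^2}=\operatorname{vol}(X)\operatorname{tr}(\sigma|_U). \tag{6.2}$$

We claim that the parallel endomorphism $A=\tau|_U$ is invertible. Let $P$ be the orthogonal projector onto $(\operatorname{im}A)^\perp$. Taking $\sigma=P\tau$ in (6.2) gives $P\tau=0$. By Theorem B(1) there is a holomorphic projection $\theta_0:T_X\to U$. Taking $\sigma=P\theta_0$ gives
$$\operatorname{vol}(X)\operatorname{rk}P=(\theta_0,P\tau)_{L^2}=0,$$
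which proves the claim.

Apply Lemma 5.3 to $\theta=A^{-1}\tau$. Since $a(v)=\bar\partial(v\phi)$, equation (6.1) says that $v\phi-f(v)-\langle v,Aw\rangle$ is holomorphic. Subtracting it from the holomorphic function $p(v)+v\phi$ gives $Q_v$. ∎

**Proposition 6.2.** *Let $U\subsetneq T_X$ be a Hermitian flat regular foliation, possibly zero, with $\mu_{\max}(T_X/U)<0$. Then $Z_\omega$ has no smooth strictly plurisubharmonic function.*

*Proof.* Suppose $\rho$ is such a function. We use the notation of Lemma 6.1 and let $\Gamma$ be the deck group. The pullback of $G^*$ to $\widetilde X$ is $V\times T^*N$, with points $(w,y,\xi)$.

*Step 1: slices.* Let $j(w,y,\xi)\in\widetilde Z$ be the covector at $(w,y)$ with $V$-component $-f$ and $N$-component $\xi$. The map $j$ is smooth and $\Gamma$-equivariant. For fixed $b\in V$, the image of $j(b,\cdot,\cdot)$ is
$$Z_b=\{w=b,\ Q=\langle\cdot,Ab\rangle\}.$$
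This is a complex submanifold of positive dimension. It has holomorphic coordinates $(y,\eta)$, where $\eta=\xi+\partial_y\phi(b,y)$. Thus $\varrho=\rho\circ j$ is $\Gamma$-invariant, and $\varrho(b,\cdot,\cdot)$ is strictly plurisubharmonic in $(y,\eta)$.

*Step 2: a concave gauge.* By (R6), choose a metric $h$ on $G^*$ with positive definite mean curvature. Put $\ell(w,y,\xi)=\log|\xi|_h^2$. On the horizontal lift of a tangent vector $u$ of $\widetilde X$, the Levi form of $\ell$ is
$$-\langle\Theta_h(u,\bar u)\xi,\xi\rangle/|\xi|_h^2.$$
By compactness there is $\delta>0$ such that, at every point with $\xi\ne0$, this is at most $-\delta$ for some unit vector $u$.

Fix $\varepsilon>0$ with $\varepsilon|dw(u)|^2\le\delta/2$ for all unit vectors $u$, and define
$$H(b,w,y,\xi)=\ell(w,y,\xi)+\varepsilon|w-b|^2.$$
For fixed $b$, and for the ordinary complex structure of $V\times T^*N$, the following holds wherever $\xi\ne0$:

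$(\ast)$ $\partial H\ne0$, and the Levi form of $H$ is negative on some vector of $\ker\partial H$.

Indeed, the fibrewise Euler field lies in the kernel of the Levi form, and $\partial H$ equals $1$ on it. Adding a multiple of it to the horizontal lift of $u$ gives the required vector.

*Step 3: a constrained maximum.* The norm of $\partial_w\ell$ is invariant under $\Gamma$ and under scaling of $\xi$, so it is bounded. Hence there is a constant $C$ with
$$\ell(b,y,\xi)\le\ell(w,y,\xi)+C|w-b|.$$

We maximize $\varrho(b,y,\xi)$ on the set $\{H\le R\}$, which includes the points with $\xi=0$. If a point of this set has $|w-b|>C/\varepsilon$, then replacing $w$ by $b$ gives a point with $H<R$ and the same value of $\varrho$. The remaining part of the set is compact modulo $\Gamma$. So the maximum is attained.

No maximum point has $H<R$, since $\varrho(b,\cdot,\cdot)$ would then have a local maximum. Consequently every maximum point satisfies
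$$H=R,\qquad |w-b|\le C/\varepsilon,\qquad \ell(w,y,\xi)\ge R-C^2/\varepsilon. \tag{6.3}$$

*Step 4: a contradiction for large $R$.* Choose maximum points for a sequence $R\to\infty$. At these points $s=|\xi|_h$ tends to infinity. After applying elements of $\Gamma$ and passing to a subsequence, $(b,w,y,\xi/s)$ converges.

Use the holomorphic coordinates $(w,y,\eta'=\eta/s)$ on $V\times Z_b$. In them,
$$H-2\log s=\ell\bigl(w,y,\eta'-s^{-1}\partial_y\phi(b,y)\bigr)+\varepsilon|w-b|^2.$$
Near the limit point, these functions converge in $C^2$ to the function considered in Step 2. Property $(\ast)$ is open in the $C^2$ topology. So for large $R$ it holds at the maximum point, for the complex structure of $V\times Z_b$.

Take a small holomorphic disc through this point, tangent to the negative vector and contained in the zero set of the Levi polynomial of $H$. On this disc, $H<R$ away from the centre. The restriction of $\varrho(b,\cdot,\cdot)$ to the disc is subharmonic and maximal at the centre, so it is constant. We obtain maximum points with $H<R$, contradicting (6.3). ∎

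**Proof of Theorem A.** By Lemma 4.2, $\mu_{\max}(T_X)\le0$. Let $F$ be the maximal subsheaf of $T_X$ of degree zero, possibly $F=0$. Then $c_1(F)=0$, and every nonzero subsheaf of $T_X/F$ has negative degree. By (R1a) and (R2), $F$ is a regular foliation.

Finite étale covers preserve these properties and the Stein property of $Z_\omega$. By Theorem B we may assume $X=Y\times X'$ and $F=T_Y\boxplus U$.

Suppose $\dim Y>0$. Write $X=Y_1\times X''$, where $Y_1$ is an irreducible Beauville–Bogomolov factor of $Y$. Since $b_1(Y_1)=0$, the class $[\omega]$ is a sum of Kähler classes pulled back from the two factors. So $Z_\omega$ is the product of their canonical extensions, and that of $Y_1$ is Stein. By (R7), $T_{Y_1}$ is pseudoeffective. But a Ricci-flat metric on $Y_1$ has holonomy $SU$ or $Sp$, which contradicts Lemma 5.2.

Hence $F=U$, and Proposition 6.2 forces $U=T_X$. By Lemma 5.3, $X$ is a quotient of $V$ by a free cocompact group of affine isometries. Bieberbach's theorem shows that $X$ is a finite étale quotient of a torus. ∎

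## 7. Proof of Corollary C

Assume $k>0$. The locus where $\pi$ has its minimal rank $2k$ is analytic and invariant under local Hamiltonian flows. So are its iterated singular loci. Hence there is a connected compact submanifold $W\subset X$ that is a union of symplectic leaves of dimension $2k$. These leaves form a regular foliation of $W$, whose determinant is trivialized by $\pi^k$.

The case $S=F$ in the proof of Proposition 4.4 shows that $\iota_{\pi^k}\omega^{2k}$ is not $\bar\partial$-exact on $W$. So it is not exact on $X$. Lemma 4.3 gives a holomorphic $2k$-form $\alpha$ on $X$ with $\alpha(\pi^k)=1$. The holomorphic $2j$-forms $\iota_{\pi^{k-j}}\alpha$ are nonzero, which proves the first assertion.

On a leaf in $W$, the form $\iota_{\pi^{k-1}}\alpha$ restricts to a nonzero constant multiple of the symplectic form. We now use [DPPT1, §§2.1–2.2], which relies on a theorem of Frejlich–Mărcuţ and does not require the leaf to be compact. It shows that if the symplectic form of a leaf extends to a holomorphic two-form on $X$, then
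$$T_X=F\oplus G,\qquad \pi=\pi_F+\pi_G,$$
with the following properties:

- $F$ and $G$ are involutive, and the rank of $F$ is the dimension of the leaf;
- $\pi_F\in H^0(\wedge^2F)$ and $\pi_G\in H^0(\wedge^2G)$ are commuting Poisson structures;
- $\pi_F$ is inverse on $F$ to a closed two-form $\sigma$ with kernel $G$.

In particular $c_1(F)=0$. By Theorem B(3), $\widetilde X$ is a product with factors tangent to $F$ and $G$. Since $d\sigma=0$, the form $\sigma$ comes from the first factor. Since $[\pi_F,\pi_G]=0$ and $\pi_F$ is nondegenerate on $F$, the bivector $\pi_G$ comes from the second. This is the required Poisson product. ∎
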